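\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\loc}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\curl}{curl}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\bf\large Finite-time blow-up for the kinetic-fluid coupling\\ when the gas is a two-dimensional perfect fluid}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
We study a two-dimensional thin spray carried by an incompressible inviscid gas. It is described by the Euler equations and a Vlasov equation, coupled through Stokes' drag. Without droplets, solutions of class $C^{1,\alpha}$ are global. We prove that this fails for the spray: for some $\alpha>0$ there are compactly supported $C^{1,\alpha}$ data whose unique solution develops infinite vorticity in finite time. There is no external force and no boundary, and the velocities and the density of droplets stay as small as one wishes. The singularity comes from an infinite cascade of vortices, each of which prepares the beam of droplets that creates the next one.
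\end{abstract}

\section{Introduction}

A spray is a cloud of droplets carried by a gas. When the droplets fill a negligible part of the volume, one describes them by their density $f(t,x,\xi)\ge0$ in position and velocity, and the gas by the equations of fluid mechanics. The two phases exchange momentum through a drag force, cf. \cite{wil,oro}.

For a viscous incompressible gas, global solutions exist for data of any size. Benjelloun, Desvillettes and Moussa \cite{bdm} proved this for a model which includes the breakup of droplets. They also pointed out that only local solutions were available once viscosity and Fokker-Planck diffusion are both absent.

We examine this inviscid situation in the case which is most favorable to global existence. The dimension is two, the gas is incompressible, and the droplets have one size and do not break up. With all constants set to one, the model is the Vlasov-Euler system on $\T^2=\R^2/\mathbb Z^2$:
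\begin{align}
&\nabla_x\cdot u=0, \label{ve1}\\
&\pa_tf+\xi\cdot\nabla_xf+\nabla_\xi\cdot[(u-\xi)f]=0, \label{ve2}\\
&\pa_tu+u\cdot\nabla_xu+\nabla_xp=\int_{\R^2}(\xi-u)\,f\dd\xi. \label{ve3}
\end{align}

When $f=0$, solutions of class $C^{1,\alpha}$ are global, by the theorem of Wolibner and H\"older \cite{wol,hol}. One could expect the droplets to be harmless, since the drag dissipates energy and $f$ obeys a maximum principle. However, the vorticity $\omega=\curl u$ now solves
\[
\pa_t\omega+u\cdot\nabla_x\omega+\omega\int_{\R^2}f\dd\xi=\int_{\R^2}\nabla_xf\wedge(\xi-u)\dd\xi ,
\]
where $a\wedge b=a_1b_2-a_2b_1$. Thus $\omega$ is fed by $\nabla_xf$, which is in turn amplified by $\nabla_xu$. Our main result shows that this loop can diverge in finite time.

\begin{thm}\label{main}
There exists $\alpha\in(0,1)$ with the following property. For all $T>0$ and $\ep>0$, the system \eqref{ve1} -- \eqref{ve3} has a solution $(u,f\ge0)$ of class $C^1$ on the time interval $[0,T)$ such that
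\begin{enumerate}[(i)]
\item for every $T'<T$, $u\in L^\infty(0,T';C^{1,\alpha}(\T^2))$ and $f\in L^\infty(0,T';C^{1,\alpha}(\T^2\times\R^2))$; in particular the initial data are of class $C^{1,\alpha}$;
\item $|u|\le\ep$ and $f\le\ep$, both functions vanish for $|x|\ge\ep$, and $f$ vanishes for $|\xi|\ge\ep$;
\item $\displaystyle\int_0^T\|\curl u(t)\|_{L^\infty(\T^2)}\dd t=+\infty$.
\end{enumerate}
Moreover, every Lipschitz solution with bounded support in $\xi$ and the same initial data coincides with $(u,f)$ as long as both exist. Hence no such solution exists on $[0,T]$.
\end{thm}

\begin{rmk}
The solution is invariant under rotations, and uniqueness holds among all solutions, symmetric or not. The exponent $\alpha$ given by the proof is very small. We do not know whether $C^\infty$ data can blow up.
\end{rmk}

Let us describe earlier work. With viscosity, global weak solutions on the torus were built in \cite{bdgm}. In dimension two, their uniqueness is proved in \cite{hmmm} and their large-time behavior is studied in \cite{ds}. Without viscosity, local smooth solutions were obtained in \cite{bd,mat} for a compressible gas, and global solutions near equilibrium in \cite{cdm} when the droplets undergo Brownian motion. For a two-dimensional perfect fluid, Moussa and Sueur \cite{ms} proved global existence when the drag is replaced by a gyroscopic force. Choi \cite{choi} obtained blow-up for sprays in a compressible gas. In dimension three, an incompressible perfect fluid can blow up by itself in the class $C^{1,\alpha}$, as shown by Elgindi \cite{elg}. To the best of our knowledge, neither global regularity nor blow-up was known for \eqref{ve1} -- \eqref{ve3}, where a singularity can only come from the coupling.

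\medskip

The mechanism is as follows. A beam of droplets aimed very precisely at the origin concentrates its drag there. By inverting an Abel transform, we can make it create, move and remove any prescribed circular vortex. Such a beam must depend very steeply on the angular momentum, so that infinitely many of them cannot simply be put in the initial data. We therefore use the $n$-th vortex to steepen an initially mild cloud, and to aim it at the origin. This cloud is the next beam, and it creates a much smaller and stronger vortex.

The idea of a cascade in which each layer amplifies the next one comes from the work of C\'ordoba, Mart\'inez-Zoroa and Zheng on the three-dimensional Euler equations \cite{cm,cmz}. Solving backward from the singular time and using compactness is a classical strategy, cf. \cite{mer}. Lemma \ref{saddle} uses Shilnikov's boundary value problem near a saddle \cite{shi}, and Lemma \ref{occ} is a transversality estimate in the spirit of \cite{gs}.

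\medskip

Section 2 builds one beam and its vortex. In Section 3 we superpose finitely many beams, obtain bounds which do not depend on their number, and prove Theorem \ref{main}. The Appendix contains four independent lemmas.

\section{Existence for a single beam}

\subsection{Definition of the reduced system}

All functions will be supported in a small disc, so we work on $\R^2$. Let $r=|x|$ and $\ee=(-x_2,x_1)/r$. We set
\[
s=1-e^{-t},\qquad S=1-e^{-T},\qquad \theta=e^t=(1-s)^{-1},
\]
and look for
\begin{equation}\label{ansatz}
u(t,x)=U(s,r)\,\ee,\qquad f(t,x,\xi)=\theta^2g(s,x,\theta\xi),
\end{equation}
where $g(s,x,v)$ is invariant under simultaneous rotations of $x$ and $v$. We also view $U$ as a radial function of $x$. The term $u\cdot\nabla u$ and the radial part of the drag are gradients of radial functions, and are absorbed by the pressure. What remains of \eqref{ve1} -- \eqref{ve3} is
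\begin{equation}\label{red}
\pa_sg+v\cdot\nabla_xg+\theta^2U\ee\cdot\nabla_vg=0,\qquad
\pa_sU=\int_{\R^2}g\,(v\cdot\ee-\theta U)\dd v .
\end{equation}
The characteristic flow of the first equation preserves the Lebesgue measure. With $\dot r=x\cdot v/r$ and $L=x\wedge v$, it reads
\begin{equation}\label{char}
\ddot r=\frac{L^2}{r^3},\qquad \dot L=r\theta^2U .
\end{equation}
In particular, \emph{$r$ is a convex function of $s$ along every trajectory.}

\subsection{Parameters and norms}

We use a sequence of scales $h_n=h_0^{K^n}$, $n\ge-1$, and we set for $n\ge0$
\begin{equation}\label{param}
\Gamma_n=h_{n-1}^{-1},\qquad B_n=\Gamma_n^{1/4},\qquad \Lambda_n=\Big(\frac{\Gamma_n^3}{2B_n}\Big)^{1/2},\qquad
\tau_n=h_{n-1}^3,\qquad N_n=N_*\log\frac1{h_n}.
\end{equation}
The constants are chosen in the following order. Lemma \ref{free} provides an absolute integer $k_0$, and we take
\[
N_*=4k_0+4,\qquad m=6N_* .
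\]
Then $K$ is taken large, depending only on $k_0$. Finally $h_0$ is taken small, depending on $K$, $T$ and $\ep$. In particular $N_n^2\le B_n$ for all $n$.

The letter $C$ stands for constants which depend only on $T$, $N_*$ and $m$. We write
\[
X\lesssim_nY\qquad\text{when}\qquad X\le h_{n-1}^{-k}\,Y ,
\]
with an exponent $k$ which depends only on $N_*$ and $m$. Constants $C$ are absorbed in such a factor because $h_0$ is small. Finitely many exponents $k$ will occur. We may therefore take $K$ so large that $X\lesssim_nY$ always implies $X\le h_n^{-1/100}Y$.

For $q>1$, we denote by $C^q$ the usual H\"older space, so that $C^{5/4}=C^{1,1/4}$. For a function $\phi$ of $x$ or of $(x,v)$, we define its local norm at scale $h_n$ by
\[
\loc{\phi}_{q,n}(z)=\frac1{h_n}\|\phi(z+h_n\,\cdot)\|_{C^q(\text{unit ball})},\qquad
\|\phi\|_{q,n}=\sup_z\loc{\phi}_{q,n}(z).
\]
Thus $|\phi|\le h_n\loc\phi_{q,n}$, $|\nabla\phi|\le C\loc\phi_{q,n}$, and $\|\phi\|_{C^{5/4}}\le Ch_n^{-1/4}\|\phi\|_{5/4,n}$.

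In the rest of this Section, $n\ge1$ is fixed. We drop it from the notation when no confusion is possible, and we write $h=h_n$ and $H=h_{n-1}$.

\subsection{Definition of the vortex}

Fix a smooth function $\beta:\R\to[0,1]$, equal to $1$ for $\sigma\le1$ and to $0$ for $\sigma\ge2$. Define $\bar r(\sigma)$ by
\[
\bar r''=\frac B2\beta^2,\qquad \bar r(\sigma)=\Gamma+3-\sigma\quad\text{for }\sigma\ge2 .
\]
On $[-N-2,8]$ we have $\bar r'\le-1$ and $\Gamma-5\le\bar r\le\Gamma+BN^2$. The \emph{coordinates of stage $n$} are the time $\sigma$ and the point $z=(y,\nu,\lambda)$ given by
\begin{equation}\label{coord}
s=S-\tau(\Gamma+3-\sigma),\qquad r=h(\bar r+y),\qquad \dot r=\frac h\tau(\bar r'+\nu),\qquad L=\frac{h^2\Lambda}{\tau}(B\beta+\lambda).
\end{equation}
We call $s_n^-$ and $s_n^+$ the times $s$ which correspond to $\sigma=-N-2$ and $\sigma=8$, and we put $s_0^+=0$. Then $s_{n-1}^+<s_n^-<s_n^+<S$, and $s_n^-\to S$. Let $Q=[-\frac12,\frac12]^3$.

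In these coordinates, \eqref{char} becomes
\begin{equation}\label{ode}
y'=\nu,\qquad \nu'=\beta\lambda+E(\sigma,z),\qquad \lambda'=\mu[U](\sigma,y)-B\beta',
\end{equation}
where
\[
\mu[U]=\frac{\tau^2}{h^2\Lambda}\,r\theta^2U,\qquad
E=\frac{(B\beta+\lambda)^2}{2B}\Big(\frac{\Gamma^3}{(\bar r+y)^3}-1\Big)+\frac{\lambda^2}{2B}.
\]
Since $\Gamma=B^4$ and $N^2\le B$, we have
\begin{equation}\label{E}
\|E(\sigma,\cdot)\|_{C^{m+2}(Q)}\le C/B\qquad\text{for }\sigma\in[-N-2,8].
\end{equation}

We now prescribe $\mu$. It has an amplifying part and an aiming part. For the first one, fix a smooth positive function $Y$ with $Y=e^\sigma$ for $\sigma\le0$ and $Y=1$ for $\sigma\ge1$. Set $\kappa=-Y'''/Y$, so that $\kappa=-1$ for $\sigma\le0$ and $\kappa=0$ for $\sigma\ge1$.

For the second one, let $P(y,\nu)$ be a polynomial of degree at most $m$, with $|P|\le1$ for a fixed norm. We associate to it linearly a smooth function $\ell_P(\sigma,y)$, supported in $2<\sigma<3$, such that
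\begin{equation}\label{lens}
\int_2^3\ell_P\big(\sigma,y+(\sigma-8)\nu\big)\dd\sigma=P(y,\nu).
\end{equation}
For $P=y^{k-j}\nu^j$ it is enough to take $\ell_P=q_{kj}(\sigma)y^k$, where $q_{kj}\in C_c^\infty(2,3)$ satisfies $\binom ki\int q_{kj}(\sigma)(\sigma-8)^i\dd\sigma=\delta_{ij}$ for $0\le i\le k$.

Let $\chi\in C_c^\infty(-1,1)$ be equal to $1$ on $[-\frac12,\frac12]$. Let $\chi_-$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. The vortex $U^*$ is defined by
\begin{equation}\label{target}
\mu[U^*](\sigma,y)=\chi(y)\Big[B\beta'(\sigma)+\chi_-(\sigma+N)\,\kappa(\sigma)\,y+\ell_P(\sigma,y)\Big].
\end{equation}
It is smooth, and supported in $-N-1\le\sigma\le3$ and $h(\Gamma-1)\le r\le\frac32\Gamma h$.

\subsection{Definition of the beam}

Let $G(s,d)$ be the function which is odd in $d$ and is given for $d\ge0$ by
\[
G(s,d)=\frac1{2\pi}\,\chi\Big(\frac d{4\Gamma h}\Big)\int_0^{\pi/2}\pa_r(rU^*)(s,d\sin\psi)\dd\psi .
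\]
It is supported in $-N-1\le\sigma\le3$ and $h(\Gamma-1)\le|d|\le4\Gamma h$. By Lemma \ref{abel},
\begin{equation}\label{inv}
\int_0^{2\pi}G(s,r\sin\psi)\sin\psi\dd\psi=U^*(s,r)\qquad\text{for }r\le2\Gamma h .
\end{equation}
Let $\bar F(s,d)$ be the supremum of $|\pa_sG|$ over $s$, $d$ and $P$, multiplied by a nonnegative cut-off function. We take this cut-off even in $d$, equal to $1$ on the set just described, and supported in $-N-2\le\sigma\le4$ and $h(\Gamma-2)\le|d|\le5\Gamma h$. Then $F=\bar F+\pa_sG$ is nonnegative, and
\begin{equation}\label{FG}
|\pa_s^i\pa_d^jF|+|\pa_s^i\pa_d^jG|\lesssim h^{1-j}\qquad\text{for }i+j\le m+4 .
\end{equation}

The speed of the beam is $c=h_{n-1}/\tau_{n-1}=H^{1-3/K}$. By rescaling a fixed bump function, we get $\eta(w)\ge0$ supported in $|w/c-1|\le H^2$, with $\int w^2\eta(w)\dd w=1$. The impact parameter and the time of closest approach of a free droplet are
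\[
d=\frac{x\wedge v}{|v|},\qquad t_*=s-\frac{x\cdot v}{|v|^2}.
\]
The \emph{free beam} and its field are
\[
g^0(s,x,v)=F(t_*,d)\,\eta(|v|),\qquad U^0(s,x)=\int_{\R^2}G(t_*,d)\,\eta(|v|)\,v\cdot\ee\dd v .
\]
We also introduce the annulus
\[
\cA_n=\{2h_n\le|x|\le h_{n-1}(\Gamma_{n-1}-4)\}\quad\text{for }n\ge2,\qquad \cA_1=\{|x|\ge2h_1\}.
\]

\begin{Lem}\label{free}
Let $s\in[s_{n-1}^+,S]$ and $1<q\le m+3$.
\begin{enumerate}[(a)]
\item We have $\pa_sg^0+v\cdot\nabla_xg^0=0$ and $\pa_sU^0=\int g^0\,v\cdot\ee\dd v$. Both functions vanish for $r<h(\Gamma-2)$.
\item The support of $g^0(s)$ has measure $\lesssim h$. If $(x,v)$ lies within distance $2h$ of it, then $x\in\cA_n$. For a given $x$, the set of such $v$ has measure $\lesssim h/|x|$.
\item $\|g^0\|_q\lesssim1$, $\loc{U^0}_q(x)\lesssim h/|x|$, and $|\nabla_vg^0|\lesssim h+|x|$.
\item $\loc{U^0-U^*}_q(x)\lesssim h$ for $|x|\le\frac32\Gamma h$. Moreover $U^0=0$ if $s\le s_n^-$ and $|x|\le2h^{3/4}$.
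\item If $n\ge2$, then at time $s_{n-1}^+$, in the coordinates of stage $n-1$, the support of $g^0$ lies in $|y|+|\nu|\le H/2$, $|\lambda|\lesssim h$. Furthermore
\[
|\pa_yg^0|+|\pa_\nu g^0|\lesssim h,\qquad |\pa_\lambda g^0|\le H^{-k_0},
\]
where $k_0$ is an absolute constant. We may also require that, on $Q$ and for $s\in[s_{n-1}^-,s_{n-1}^+]$, the gradients in $z$ and in $(x,v)$ of a rotation invariant function are comparable up to the factor $H^{-k_0}$.
\end{enumerate}
\end{Lem}

\begin{proof}[Proof of Lemma \ref{free}]
The quantities $t_*$, $d$ and $|v|$ are constant along free trajectories. With $x=(r,0)$ and $v=w(\cos\psi,\sin\psi)$, we have
\begin{equation}\label{polar}
U^0(s,r)=\int_0^\infty\!\!\int_0^{2\pi}G\Big(s-\frac{r\cos\psi}w,\,r\sin\psi\Big)\sin\psi\;w^2\eta(w)\dd\psi\dd w .
\end{equation}
The same formula with $F$ in place of $G$ gives $\int g^0v\cdot\ee\dd v$. The part $\bar F$ does not contribute, as one sees by changing $\psi$ into $-\psi$. Since $r\ge|d|$, we get (a).

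On the support of $g^0$ we have $0\le S-t_*\le2\Gamma\tau=2H^2$, $|x\wedge v|\lesssim h$, and
\[
|x|^2=d^2+|v|^2(s-t_*)^2 .
\]
For $n\ge2$ we also have $c\,(S-s_{n-1}^+)=H(\Gamma_{n-1}-5)$, whence $|x|\le H(\Gamma_{n-1}-\frac92)$. This proves (b).

The derivatives of $t_*$, $d$ and $\eta(|v|)$ of order at most $m+4$ are $\lesssim1$, and $|\nabla_vd|\lesssim|x|$. So (c) follows from \eqref{FG} and (b).

For (d), subtract \eqref{inv} from \eqref{polar} and apply Taylor's formula to the delay $r\cos\psi/w$, which is $\lesssim h$. If $r\le2h^{3/4}$, this delay is smaller than $\tau$, which gives the second assertion.

At time $s_{n-1}^+$, the description of the support above gives
\[
|y|\le CH^2(\Gamma_{n-1}+\tau_{n-1}^{-1}),\qquad |\nu|\le CH^2,\qquad |\lambda|\lesssim h ,
\]
and $\Gamma_{n-1}+\tau_{n-1}^{-1}\le H^{-1/2}$. The derivatives of $d=L/|v|$ with respect to $y$ and $\nu$ contain a factor $L$, so they are $\lesssim h$. With \eqref{FG}, this bounds $\pa_yg^0$ and $\pa_\nu g^0$. The last two assertions involve a fixed number of derivatives, and a fixed number of factors among $\Gamma_j$, $B_j$, $\Lambda_j$, $N_j$, $\tau_j^{-1}$ ($j=n-1,n$), $c^{-1}$ and $H^{-1}$. Each of these is at most $H^{-3}$. The numbers $T$ and $m$ enter only through multiplicative constants, which one more power of $H$ absorbs. Hence $k_0$ is absolute.
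\end{proof}

\subsection{Estimates for the interacting beam}

The beam crosses its own vortex so quickly that it remains almost free. We prove this in the presence of a small additional field $W$.

\begin{prop}\label{transit}
Let $q\in\{5/4,m+2\}$ and $s_0\in[s_{n-1}^+,S]$. Let $W$ be smooth and radial, with $\loc{W(s)}_q\le h$ on $\cA_n$. Let $(g,V)$ be a smooth solution on $[s_0,S]$ of
\[
\pa_sg+v\cdot\nabla_xg+\theta^2(V+W)\ee\cdot\nabla_vg=0,\qquad \pa_sV=\int g\,\big(v\cdot\ee-\theta(V+W)\big)\dd v,
\]
with $(g,V)(S)=(g^0,U^0)(S)$. Then, on $[s_0,S]$, the support of $g(s)$ lies within distance $h/2$ of that of $g^0(s)$, and
\begin{equation}\label{near}
\|g-g^0\|_q+\|V-U^0\|_q\lesssim h^{2/5}.
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{transit}]
Assume that, on an interval $[s_1,S]$,
\begin{equation}\label{boot1}
\loc{V(s)}_q(x)\le h^{2/5}|x|^{-1/2}.
\end{equation}
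In the variables $(x_0,v)$, where $x=x_0+(s-S)v$, the characteristics are the flow of the vector field $\theta^2(V+W)\big((S-s)\ee,\ee\big)$. Take $(x_0,v)\in\supp g^0(S)$ and let $X(s)=x_0+(s-S)v$. Then $X(s)\in\cA_n$ and $|X(s)|\ge|v||s-t_*|$, so that
\[
\int_{s_1}^S\loc{V+W}_q(X(s))\dd s\lesssim h^{2/5}.
\]
Dilate the ball of center $(x_0,v)$ and radius $h/2$ by the factor $1/h$. We obtain a vector field whose $C^q$ norm has time integral $\lesssim h^{2/5}$. On a smaller concentric ball, its flow and the inverse flow are therefore at $C^q$ distance $\lesssim h^{2/5}$ from the identity. In the original scale, the support is displaced by an amount $\lesssim h^{7/5}$. Composing with $g^0(S)$, which satisfies $\|g^0(S)\|_{q+1}\lesssim1$, we get $\|g-g^0\|_q\lesssim h^{2/5}$.

Next,
\[
(V-U^0)(s)=-\int_s^S\!\!\int\big[(g-g^0)\,v\cdot\ee-\theta g\,(V+W)\big]\dd v\dd s'.
\]
On $\cA_n$ we have $h\loc{V+W}_q\le Ch^{9/10}$, so the integrand has norm $\lesssim h^{2/5}$. By Lemma \ref{free}(b),
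\[
\loc{V-U^0}_q(x)\lesssim h^{2/5}\,\frac h{|x|}.
\]
All these local norms vanish for $|x|\le h$. We thus obtain \eqref{near}, together with $\loc V_q\lesssim h/|x|\le h^{1/2}|x|^{-1/2}$. This improves \eqref{boot1} by a factor $1/2$. As the improved bound holds at time $S$, we may take $s_1=s_0$ by continuity.
\end{proof}

Take $W=0$ and $q=m+2$. By Proposition \ref{transit} and Lemma \ref{local}, the solution of \eqref{red} with final data $(g^0,U^0)(S)$ exists on $[s_{n-1}^+,S]$. We call it the \emph{isolated solution} and denote it by $(\bar g,\bar U)$. It depends continuously on $P$ in every $C^k$ norm. By \eqref{near} and Lemma \ref{free}(d),
\begin{equation}\label{mubar}
\|\mu[\bar U]-\mu[U^*]\|_{C^{m+2}([-1/2,1/2])}\le1/B\qquad\text{for }\sigma\in[-N-2,8].
\end{equation}

\subsection{Application of Brouwer's Theorem}

The error in \eqref{mubar} is small, but far too large for aiming the next beam. We correct its effect by choosing $P$. Below, $M^\top$ is the transpose of $M$.

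\begin{prop}\label{aim}
There exist a polynomial $P=P_n$ and a $C^1$ function $\Phi$ on $\{|y|+|\nu|\le h\}$, with $|\Phi|+|\nabla\Phi|\le Ch^m$, such that the following holds. Let $z_*$ solve \eqref{ode} with $U=\bar U$ and $z_*(8)=(y,\nu,\Phi(y,\nu))$. Then $z_*$ stays in $\frac12Q$ on $[-N-2,8]$. Moreover, the differential $M_*$ of the flow from time $-N-2$ to time $8$ along $z_*$ satisfies
\begin{equation}\label{gain}
\big|M_*^\top\big(-\nabla\Phi(y,\nu),1\big)\big|\le Ce^{-N/2}.
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{aim}]
By \eqref{E}, \eqref{target} and \eqref{mubar}, the vector field of \eqref{ode} with $U=\bar U$ differs by at most $C/B$, in $C^{m+2}(Q)$, from that of the model
\begin{equation}\label{model}
y'=\nu,\qquad \nu'=\beta\lambda,\qquad \lambda'=\chi_-(\sigma+N)\,\kappa\,y+\ell_P(\sigma,y).
\end{equation}

\emph{Step 1: the model.} On $[-N,0]$ it reads $z'=(\nu,\lambda,-y)$. With $\zeta=e^{i\pi/3}$, the coordinates
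\[
a=\zeta^2y+\zeta\nu+\lambda\in\mathbb C,\qquad b=y-\nu+\lambda\in\R
\]
satisfy $a'=\zeta a$ and $b'=-b$. On $[0,1]$, the quantity $Y''y-Y'\nu+Y\lambda$ is conserved. It equals $b$ at time $0$ and $\lambda$ at time $1$. So the plane $\{b=0\}$ is mapped linearly onto the plane $\{\lambda=0\}$.

After time $1$, the solutions issued from this plane have $\nu'=0$, since $\lambda=0$ on $[1,2]$ and $\beta=0$ on $[2,8]$. By \eqref{lens}, the solution with $(a,b)(0)=(a_0,0)$ therefore ends at
\[
z(8)=\big(Ia_0,\,P(Ia_0)\big),
\]
where $I:\mathbb C\to\R^2$ is a fixed real linear isomorphism.

\emph{Step 2: the true system.} Let $\varrho>0$ be small, depending only on $m$, and assume $|P|\le\varrho$. For $|a_0|\le\varrho$, Lemma \ref{saddle} gives a solution of \eqref{ode} on $[-N,0]$ with $a(0)=a_0$ and $b(-N)=0$. As a function of $a_0$, it is within $C/B$ of the solution of the model in $C^{m+1}$ norm, uniformly in $\sigma$.

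The intervals $[-N-2,-N]$ and $[0,8]$ have fixed length. Hence this solution extends to $[-N-2,8]$, stays in $\frac12Q$, and remains within $C/B$ of the model in $C^{m+1}$ norm. By the inverse function theorem, the points $z(8)$ contain a graph $\lambda=\Phi_P(y,\nu)$ over a fixed disc centered at $0$, on which
\[
\|\Phi_P-P\|_{C^{m+1}}\le C/B .
\]
The vector $(-\nabla\Phi_P,1)$ is normal to this graph. Transported back to time $0$, it is bounded by $C$, and it annihilates the tangent plane of the surface $a_0\mapsto z(0)$. So \eqref{gain} follows from the last assertion of Lemma \ref{saddle}.

\emph{Step 3: choice of $P$.} Let $\mathcal T\Phi_P$ be the Taylor polynomial of degree $m$ of $\Phi_P$ at the origin. The map $P\mapsto P-\mathcal T\Phi_P$ is continuous, and its values have norm at most $C/B\le\varrho$. By Brouwer's Theorem it has a fixed point $P_n$ in the ball $|P|\le\varrho$. Then $\Phi=\Phi_{P_n}$ vanishes to order $m$ at the origin and is bounded in $C^{m+1}$, which concludes the proof.
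\end{proof}

From now on, $g_n^0$, $U_n^0$, $\bar g_n$ and $\bar U_n$ are the objects built with $P=P_n$.

\section{Passage to the limit and Proof of the main Theorem}

For $J\ge1$, we solve \eqref{red} backward in time from the smooth data
\[
g(S)=\sum_{n=1}^Jg_n^0(S),\qquad U(S)=\sum_{n=1}^JU_n^0(S).
\]
We split the solution as $g=\sum g_n$ and $U=\sum U_n$. Here $g_n\ge0$ is $g_n^0(S)$ transported by the flow, and
\begin{equation}\label{Un}
U_n(s)=U_n^0(S)-\int_s^S\!\!\int g_n\,(v\cdot\ee-\theta U)\dd v\dd s' .
\end{equation}

\subsection{Uniform bounds with respect to $J$}

\begin{prop}\label{unif}
The solution exists on $[0,S]$, and it is supported in $|x|\le2h_0^{1/2}$, $|v|\le h_0^{1/2}$. For $1\le n\le J$:
\begin{enumerate}[(a)]
\item $\|g_n(s)\|_{5/4,n}+\|U_n(s)\|_{5/4,n}\lesssim_n1$ on $[0,S]$, and $g_n$, $U_n$ vanish for $r\le2h_n$;
\item $\|U_n(s)\|_{5/4,n}\le h_n^{1/10}$ for $s\le s_n^-$, and, if $n\ge2$, $|\nabla_{x,v}g_n(s)|\le h_{n-1}$ for $s\le s_{n-1}^-$;
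\item in the coordinates of stage $n$, $|\pa_y\mu[U](\sigma,0)|\ge1/2$ for $\sigma\in[-N_n,0]$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{unif}]
Assume that the solution exists on $[s_0,S]$ and satisfies there, for all $n\le J$,
\begin{equation}\label{H}
\supp g_n\subset\{r\ge h_n(\Gamma_n-3),\ |v|\le1\},\qquad \loc{U_n}_{5/4,n}(x)\le h_n^{2/5}|x|^{-1/2}.
\end{equation}
We shall improve these bounds. All the times considered below belong to $[s_0,S]$. We write $h=h_n$ and $N=N_n$, so that $h_{n+1}=h^K$.

\medskip
\noindent\textbf{Fact 1.} \emph{On the $h$-neighborhood of $\cA_n$, the field $W=U-U_n$ has $C^{5/4}$ norm at most $h^{K/10}$. Moreover $|U|\le1$, and $h\loc U_{5/4,n}(x)\le1$ for $|x|\ge2h$.}

\smallskip
\noindent\emph{Proof of Fact 1.} By \eqref{Un} and \eqref{H}, $U_j$ vanishes for $r<h_j(\Gamma_j-3)$. Hence the fields $U_j$ with $j<n$ vanish on this neighborhood. On $\{|x|\ge h\}$, the sum of the fields $U_j$ with $j>n$ has $C^{5/4}$ norm at most
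\[
C\sum_{j>n}h_j^{-1/4}\,h_j^{2/5}\,h^{-1/2}\le h^{K/10}.
\]
Finally $h_j\|U_j\|_{5/4,j}\le h_j^{9/10}$ for every $j$, and $h\loc{U_j}_{5/4,n}\le Ch_j\loc{U_j}_{5/4,j}$ for $j\le n$. This gives the last two assertions.

\smallskip
In particular, Proposition \ref{transit} applies to $(g_n,U_n)$ with $q=5/4$. For $s\ge s_{n-1}^+$, the support of $g_n$ is within $h/2$ of that of $g_n^0$, and
\begin{equation}\label{near2}
\|g_n-g_n^0\|_{5/4,n}+\|U_n-U_n^0\|_{5/4,n}\lesssim_nh^{2/5}.
\end{equation}

\medskip
\noindent\textbf{Fact 2.} \emph{For $s\in[s_n^-,s_n^+]$, we have $\|\mu[U]-\mu[\bar U_n]\|_{C^1([-1/2,1/2])}\le h^m$.}

\smallskip
\noindent\emph{Proof of Fact 2.} Let $\delta g=g_n-\bar g_n$ and $D=U_n-\bar U_n$. They vanish at time $S$, and on $[s_{n-1}^+,S]$ they solve
\begin{align*}
&\pa_s\delta g+v\cdot\nabla_x\delta g+\theta^2U\ee\cdot\nabla_v\delta g=-\theta^2(D+W)\,\ee\cdot\nabla_v\bar g_n,\\
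&\pa_sD=\int\delta g\,(v\cdot\ee-\theta U)\dd v-\theta(D+W)\int\bar g_n\dd v .
\end{align*}
Lemma \ref{free}(b,c) and \eqref{near} give $\int\bar g_n\dd v\le1$ and, on the spatial support of $\bar g_n$,
\[
\int|\nabla_v\bar g_n|\dd v\lesssim_n\big(h+|x|+h^{2/5}\big)\frac h{|x|}\lesssim_nh^{2/5}.
\]
So this integral is also at most $1$. Since $|W|\le h^{K/10}$ on this support, Gr\"onwall's lemma for $\|\delta g\|_{L^1}+\|D\|_{L^1}$ yields $\|D\|_{L^1}\le Ch^{K/10}$. By \eqref{near} and \eqref{near2}, $\|D\|_{C^{5/4}}\le1$. Interpolating in $\R^2$, we get
\[
\|D\|_{C^1}\le C\|D\|_{L^1}^{1/13}\|D\|_{C^{5/4}}^{12/13}\le Ch^{K/130}.
\]
The ring $|y|\le1/2$ is contained in $\cA_n$, and $U-\bar U_n=D+W$. The norm to be estimated is thus at most $Ch^{-1}h^{K/130}\le h^m$.

\medskip
\noindent\textbf{Fact 3.} \emph{For $s\le s_n^-$ and $|x|\le h^{3/4}$, we have $\loc{U_n}_{5/4,n}(x)\lesssim_nh^{2/5}$.}

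\smallskip
\noindent\emph{Proof of Fact 3.} For $s\ge s_{n-1}^+$, this follows from \eqref{near2} and Lemma \ref{free}(d). If $n\ge2$, then at time $s_{n-1}^+$ the droplets of $g_n$ satisfy $\dot r<0$ and $r\ge h_{n-1}$, by Lemma \ref{free}(e). Since $r$ is convex along trajectories, they satisfy $r\ge h_{n-1}$ at all earlier times. So $U_n$ does not depend on $s\le s_{n-1}^+$ in the disc $r<h_{n-1}$.

\medskip
Let now $n<J$. We call \emph{relevant} the trajectories which, at time $s_n^+$, are within distance $h_{n+1}^{1/2}$ of the support of $g_{n+1}$.

\medskip
\noindent\textbf{Fact 4.} \emph{On $[s_n^-,s_n^+]$, relevant trajectories stay in $Q$, in the coordinates of stage $n$. Along them, the differentials of the flow and of its inverse are $\lesssim_{n+1}1$. Moreover $|\nabla_{x,v}g_{n+1}(s_n^-)|\le Ch^2$.}

\smallskip
\noindent\emph{Proof of Fact 4.} By Lemma \ref{free}(e) and the statement about supports in Fact 1, a relevant trajectory $z$ satisfies $|y|+|\nu|\le h$ and $|\lambda|\le h^m$ at $\sigma=8$. Let $z_*$ be the trajectory of Proposition \ref{aim} with the same $(y,\nu)$ at that time. Then $|z(8)-z_*(8)|\le Ch^m$.

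By Fact 2, the vector fields which drive $z$ and $z_*$ differ by at most $h^m$ in $C^1(Q)$. Their Lipschitz constants are at most $2$ for $\sigma\in[-N,0]$, because $(y,\nu,\lambda)\mapsto(\nu,\lambda,-y)$ is an isometry. They are at most $C$ at the other times. The second vector field is bounded in $C^2(Q)$. As $h^m=e^{-6N}$, Gr\"onwall's lemma gives
\[
|z-z_*|\le Ce^{2N}h^m=Ce^{-4N}.
\]
So $z$ stays in $Q$. The differentials of both flows, between any two times, are bounded by $Ce^{2N}=Ch^{-2N_*}$. This proves the first two assertions.

Let $M$ be the differential of the flow from $-N-2$ to $8$ along $z$. By Duhamel's formula, $|M-M_*|\le CNe^{4N}h^m\le e^{-N}$. With \eqref{gain} and $|\nabla\Phi|\le Ch^m$, we obtain
\[
|M^\top(0,0,1)|\le Ce^{-N/2}=Ch^{2k_0+2}.
\]
By Lemma \ref{free}(e) and \eqref{near2}, both applied to the beam $n+1$,
\[
\nabla_zg_{n+1}(s_n^+)=(0,0,\gamma)+O(h^{K/3}),\qquad|\gamma|\le h^{-k_0}.
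\]
Since $g_{n+1}$ is constant along trajectories, its gradient at time $s_n^-$ is obtained by applying $M^\top$. Going back to the variables $(x,v)$, we find
\[
|\nabla_{x,v}g_{n+1}(s_n^-)|\le Ch^{-k_0}\big(h^{-k_0}h^{2k_0+2}+h^{-2N_*}h^{K/3}\big)\le Ch^2 .
\]

\medskip
\noindent\textbf{Fact 5.} \emph{For $s\le s_n^+$, relevant trajectories satisfy $h\le r\le h^{3/4}$ and $|v|\le h^{3/4}$, and we have $\|g_{n+1}(s)\|_{5/4,n+1}\lesssim_{n+1}1$. For $s\le s_n^-$, we have $|\nabla_{x,v}g_{n+1}(s)|\le h$.}

\smallskip
\noindent\emph{Proof of Fact 5.} By Fact 4 and \eqref{coord}, on $[s_n^-,s_n^+]$ these trajectories satisfy
\[
r\ge h(\Gamma_n-6),\qquad \dot r<0,\qquad r+|v|\lesssim_nh .
\]
By convexity, the lower bound on $r$ persists at earlier times. For $s\le s_n^-$ and $2h\le r\le h^{3/4}$, Facts 1 and 3 give $|U|\le h$ and $|\nabla(U\ee)|\le1$. Hence $r+|v|\lesssim_nh$ persists too, and the trajectories do not reach $r=h^{3/4}$. Along them, the differentials of the flow and of its inverse are bounded by $C$ for times before $s_n^-$. With Fact 4, this gives the bound on the gradient.

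For $s\le s_n^+$, the differentials of the flow and of its inverse along relevant trajectories are thus $\lesssim_{n+1}1$. It follows that every ball of radius $h_{n+1}$ which meets $\supp g_{n+1}(s)$ consists of relevant trajectories. By \eqref{H} and Fact 1, the field $U\ee$ has $C^{5/4}$ norm at most $h^{-1}$ in the region that they visit. Applying Duhamel's formula to the difference of the differentials along two trajectories, we see that the flow from $s$ to $s_n^+$ has $C^{5/4}$ norm $\lesssim_{n+1}1$ on such a ball. We conclude by composing with $g_{n+1}(s_n^+)$, whose norm is $\lesssim_{n+1}1$ by \eqref{near2}.

\medskip
\noindent\textbf{Fact 6.} \emph{For every $n\le J$, we have $\|g_n\|_{5/4,n}\lesssim_n1$ and}
\begin{equation}\label{Himp}
\supp g_n\subset\{r\ge h_n(\Gamma_n-\tfrac52),\ |v|\le h_0^{1/2}\},\qquad \loc{U_n}_{5/4,n}(x)\lesssim_nh_n^{1/2}|x|^{-1/2}.
\end{equation}

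\smallskip
\noindent\emph{Proof of Fact 6.} The assertions on $g_n$ come from Fact 1 for $s\ge s_{n-1}^+$, and from Fact 5 for $s\le s_{n-1}^+$. By the last assertion of Fact 1, the integrand of \eqref{Un} has norm $\lesssim_n1$. It is supported in $\supp g_n$, which is transported by the flow and has measure $\lesssim_nh_n$. The bound on $U_n$ then follows from Lemma \ref{occ} and Lemma \ref{free}(c).

\medskip
The bounds \eqref{Himp} hold at time $S$, and they are strictly stronger than \eqref{H}. Together with the bound on $g_n$, they control the $C^1$ norm and the support of the solution. By Lemma \ref{local} and continuity, the solution exists on $[0,S]$, and all the Facts hold with $s_0=0$.

Fact 6 gives (a) and the statement about supports. For $s\le s_n^-$, the local norm of $U_n$ is $\lesssim_nh^{2/5}$ when $|x|\le h^{3/4}$, by Fact 3. It is $\lesssim_nh^{1/8}$ when $|x|\ge h^{3/4}$, by \eqref{Himp}. With Fact 5, this gives (b). Finally $\pa_y\mu[U^*](\sigma,0)=-1$ on $[-N,0]$, so (c) follows from \eqref{mubar} and Fact 2.
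\end{proof}

\subsection{Compactness properties}

We set $\alpha=1/(10K)$, and we now write $(g^J,U^J)$ for the solution with $J$ beams. By Proposition \ref{unif}(a), the functions $g_n^J$ and $U_n^J\ee$ are bounded by $h_n^{99/100}$, and their $C^{5/4}$ norms are at most $h_n^{-1/2}$. By Proposition \ref{unif}(b), if $n\ge2$ and $s\le s_{n-1}^-$, their $C^1$ norms are at most $Ch_{n-1}$. Interpolation gives
\[
\|g_n^J(s)\|_{C^{1,\alpha}}+\|U_n^J(s)\ee\|_{C^{1,\alpha}}\le Ch_{n-1}^{1-4\alpha}\,h_n^{-2\alpha}\le h_{n-1}^{1/2}\qquad\text{for }s\le s_{n-1}^- .
\]
Let $S'<S$. Since $s_n^-\to S$, this estimate holds on $[0,S']$ for all but finitely many $n$. So $(g^J,U^J\ee)$ is bounded in $L^\infty(0,S';C^{1,\alpha})$, uniformly in $J$. By \eqref{red}, its time derivative is bounded as well.

By Ascoli's Theorem and a diagonal extraction, a subsequence converges in $C([0,S'];C^1)$ for every $S'<S$. The limit $(g,U\ee)$ satisfies the same bounds and solves \eqref{red}.

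Define $(u,f)$ by \eqref{ansatz}. The drag $\mathcal F=\int(\xi-u)f\dd\xi$ is continuous and commutes with rotations, so it vanishes at $x=0$. Its azimuthal part is therefore continuous, and $(u,f)$ is of class $C^1$ in all variables. Equation \eqref{ve3} holds with the compactly supported radial pressure given by
\[
\pa_rp=\frac{U^2}r+\mathcal F\cdot\frac xr .
\]
For $h_0$ small, we obtain a solution on $\T^2$ which satisfies (i) and (ii).

\subsection{Blow-up and uniqueness}

Proposition \ref{unif}(c) passes to the limit. In the coordinates of stage $n$, at $y=0$ and for $\sigma\in[-N_n,0]$, we have $r\le2\Gamma_nh_n$ and $\Lambda_n\ge\Gamma_n$. Hence
\[
|\curl u|=\frac1r|\pa_r(rU)|=\frac{h_n\Lambda_n}{r\,\tau_n^2\,\theta^2}\,|\pa_y\mu[U]|\ge\frac{e^{-2T}}{4\tau_n^2}.
\]
This holds on a time interval of length at least $N_n\tau_n$. Since $N_n/\tau_n\to\infty$, we get (iii).

Let finally $(\tilde u,\tilde f)$ be a Lipschitz solution on $[0,T']$, $T'<T$, with the same data and with bounded support in $\xi$. Multiply the equations for $\tilde u-u$ and $\tilde f-f$ by these functions and integrate. We find
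\begin{align*}
\frac12\frac{\mathrm d}{\mathrm dt}\|\tilde u-u\|_{L^2}^2&\le C'\|\tilde u-u\|_{L^2}^2+C'\|\tilde f-f\|_{L^2}\|\tilde u-u\|_{L^2},\\
\frac12\frac{\mathrm d}{\mathrm dt}\|\tilde f-f\|_{L^2}^2&\le\|\tilde f-f\|_{L^2}^2+C'\|\tilde f-f\|_{L^2}\|\tilde u-u\|_{L^2},
\end{align*}
where $C'$ depends on the Lipschitz norms and on the supports. By Gr\"onwall's lemma, the two solutions coincide. This ends the proof of Theorem \ref{main}. \hfill$\square$

\section{Appendix}

\subsection{Inversion of an Abel transform}

\begin{Lem}\label{abel}
Let $V\in C^1([0,R])$, and let $G$ be odd, with $G(d)=\frac1{2\pi}\int_0^{\pi/2}(rV)'(d\sin\psi)\dd\psi$ for $0<d\le R$. Then $\int_0^{2\pi}G(r\sin\psi)\sin\psi\dd\psi=V(r)$ for $0<r\le R$.
\end{Lem}

\begin{proof}
Let $I_k=\int_0^{\pi/2}\sin^k\psi\dd\psi$. For $V=r^k$, the integral equals $\frac2\pi(k+1)I_kI_{k+1}r^k$, which is $r^k$ by Wallis' identity. We conclude by density of polynomials in $C^1([0,R])$.
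\end{proof}

\subsection{Time spent by a thin set over a point}

\begin{Lem}\label{occ}
Let $\Omega(s)$, $s\in[s_0,S]$, be a compact rotation invariant subset of $\{x\ne0,\ |v|\le1\}$, transported by the flow of \eqref{char} for a smooth field $U$. Let $|\Omega|$ be its measure. Then, for almost every $x$,
\begin{equation}\label{occ1}
\int_{s_0}^S\big|\{v:(x,v)\in\Omega(s)\}\big|\dd s\le5\,\big(|\Omega|/|x|\big)^{1/2}.
\end{equation}
Consequently, if $\phi(s)$ is smooth, supported in $\Omega(s)$, and $\|\phi(s)\|_{5/4,n}\le A$, then for $|x|\ge2h_n$
\[
\Big\langle\int_{s_0}^S\!\!\int\phi\dd v\dd s\Big\rangle_{5/4,n}(x)\le CA\,\big(|\Omega|/|x|\big)^{1/2}.
\]
\end{Lem}

\begin{proof}
Let $\delta>0$ be rational. The velocities with $|\dot r|\le\delta$ contribute at most $4\delta$ to \eqref{occ1}. Let $\mathcal O(r)$ be the contribution of the other ones. Since $r$ is convex along a trajectory, the time that it spends in $\{r_1\le r\le r_2,\ |\dot r|>\delta\}$ is at most $2(r_2-r_1)/\delta$. The flow preserves the measure, so that
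\[
\int_{r_1}^{r_2}2\pi r\,\mathcal O(r)\dd r\le\frac{2(r_2-r_1)}\delta\,|\Omega| .
\]
Hence $\mathcal O(r)\le|\Omega|/(\pi r\delta)$ almost everywhere. Letting $\delta$ tend to $(|\Omega|/r)^{1/2}$ gives \eqref{occ1}.

The functions $\phi(s,x,\cdot)$ and $\nabla_x\phi(s,x,\cdot)$ are supported in the fiber of $\Omega(s)$ over $x$. The function $\nabla_x\phi(s,x,\cdot)-\nabla_x\phi(s,x',\cdot)$ is supported in the union of two such fibers. So \eqref{occ1} gives the bounds which make up the last assertion for almost all $x$ and $x'$, and then everywhere by continuity.
\end{proof}

\subsection{Trajectories near a saddle}

\begin{Lem}\label{saddle}
Let $k\ge1$, $\varrho>0$ and $\zeta=e^{i\pi/3}$. For $z=(a,b)\in\mathbb C\times\R$ and $\sigma\in[-N,0]$, consider
\[
a'=\zeta a+R^a(\sigma,z),\qquad b'=-b+R^b(\sigma,z),
\]
where $R$ is continuous in $\sigma$ with values in $C^{k+1}(\{|z|\le2\varrho\})$, with norm at most $\delta$. Assume that $\delta$ is small, depending only on $k$ and $\varrho$. Then, for $|a_0|\le\varrho$, there is a unique solution in $\{|z|\le2\varrho\}$ with $a(0)=a_0$ and $b(-N)=0$.

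As a $C^k$ function of $a_0$, this solution depends continuously on $R$, and it differs from $(e^{\zeta\sigma}a_0,0)$ by at most $C_{k,\varrho}\,\delta$, uniformly in $\sigma$ and $N$.

Let $M$ be the differential of the flow from $-N$ to $0$ along this solution. If a covector $\varphi_0$ annihilates the tangent plane of the surface $a_0\mapsto z(0)$, then $|M^\top\varphi_0|\le e^{-N/2}|\varphi_0|$.
\end{Lem}

\begin{proof}
The problem is equivalent to
\[
a(\sigma)=e^{\zeta\sigma}a_0-\int_\sigma^0e^{\zeta(\sigma-\sigma')}R^a(\sigma',z(\sigma'))\dd\sigma',\qquad
b(\sigma)=\int_{-N}^\sigma e^{-(\sigma-\sigma')}R^b(\sigma',z(\sigma'))\dd\sigma' .
\]
Since $\operatorname{Re}\zeta=1/2$, both integral operators have norm at most $2$ on $C([-N,0])$. The integral terms thus define a $C^k$ map of $z\in C([-N,0])$, with $C^k$ norm at most $C_k\delta$. The contraction principle with parameters gives all the assertions but the last one.

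Let $\varphi(\sigma)=(\varphi_a,\varphi_b)$ solve the adjoint linearized equation with $\varphi(0)=\varphi_0$, so that $\varphi(-N)=M^\top\varphi_0$. It annihilates the two vectors $\pa_{a_0}z(\sigma)$ at all times. These vectors are independent, and at time $-N$ they lie in the plane $\{b=0\}$. Hence $\varphi_a(-N)=0$. The quantity $\mathcal Q=|\varphi_b|^2-|\varphi_a|^2$ satisfies
\[
\mathcal Q'=2|\varphi_b|^2+|\varphi_a|^2+O(\delta|\varphi|^2)\ge\mathcal Q .
\]
Therefore $|\varphi_0|^2\ge\mathcal Q(0)\ge e^N\mathcal Q(-N)=e^N|\varphi(-N)|^2$.
\end{proof}

\subsection{Local existence for the reduced system}

\begin{Lem}\label{local}
Let smooth rotation invariant data for \eqref{red} be given at time $S$, with compact support in $\{x\ne0\}$. Then there is a unique smooth solution for $s\le S$ close to $S$. It can be continued backward as long as its $C^1$ norm stays bounded and its support stays in a compact subset of $\{x\ne0\}$. On compact intervals of existence, it depends continuously on the data in every $C^k$ norm.
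\end{Lem}

\begin{proof}
On a compact subset of $\{x\ne0\}$, the field $\ee$ is smooth. Let $A_k=\|g\|_{C^k}+\|U\|_{C^k}$. Differentiating \eqref{red} and using the usual tame estimates for products and commutators, we get
\[
A_k(s)\le A_k(S)+C_k\int_s^S(1+A_1)A_k\dd s'\qquad(k\ge1).
\]
The difference of two solutions obeys a linear Gr\"onwall inequality in the uniform norm, with a constant which depends only on their $C^1$ norms and supports. The same estimates hold for the iteration in which one solves the transport equation with a given $U$, and then integrates the second equation to update $U$. This iteration preserves the symmetry, and converges on a time interval which depends only on $A_1(S)$ and on the support of the data. The continuation criterion follows. Continuous dependence in $C^k$ is obtained by interpolation.
\end{proof}

\end{document}
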